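# The Ekedahl–Shepherd-Barron–Taylor conjecture for isomonodromy foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an isomonodromy foliation which is closed under $p$-th powers for almost all primes $p$ has algebraic leaves. This proves the main conjecture of Menzies' thesis, previously known under a hypothesis on integral points of character varieties. We prove it not only for the whole moduli space of flat bundles but for every algebraic invariant subvariety, and we allow logarithmic poles with arbitrary exponents. The proof degenerates the foliation at infinity to one governed by periods of abelian differentials.

## 1. Introduction

A foliation on a smooth complex variety is *$p$-closed for almost all $p$* if it has a model over a finitely generated ring $R\subset\mathbb C$ whose reduction at every closed point of $\operatorname{Spec}R$ is stable under $v\mapsto v^p$. A leaf is *algebraic* if its Zariski closure has the same dimension as the leaf. The conjecture of Ekedahl, Shepherd-Barron and Taylor [ESBT], [Bo] says that such a foliation has algebraic leaves. It contains the Grothendieck–Katz conjecture, which Katz [K2] proved for Gauss–Manin connections.

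For a smooth projective family $X\to S$, the non-abelian Gauss–Manin connection is the isomonodromy foliation on the moduli space $M_{dR}(X/S,r)$ of flat bundles [Si]. The main conjecture of Menzies' thesis [M] is that the Ekedahl–Shepherd-Barron–Taylor conjecture holds for this foliation.

### Previous results

* Menzies [M] showed that vanishing $p$-curvature forces the non-abelian Kodaira–Spencer map to vanish, provided relative Frobenius lifts modulo $p^2$.
* Lam and Litt [LL2] proved a non-abelian Katz formula; see also Barz [Ba]. Suppose the $p$-curvature vanishes on the whole moduli stack for infinitely many $p$. They deduce that $\pi_1(S)$ acts through a finite group on the $\overline{\mathbb Z}$-points of the $SL_r$-character variety. This gives Menzies' conjecture when every component has a $\overline{\mathbb Z}$-point, as happens for $r=2$, for relative curves, and for irreducible character varieties. In general that hypothesis is a conjecture containing Simpson's integrality conjecture.
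* For individual leaves, Lam and Litt [LL1] proved an arithmetic criterion for algebraicity when the leaf passes through a Picard–Fuchs equation.

### New results

Let $\overline X\to S$ be a smooth projective morphism with connected fibres over a smooth irreducible complex variety. Let $D\subset\overline X$ be a relative simple normal crossings divisor, possibly empty, and put $X=\overline X\setminus D$.

An *isomonodromic family* consists of:

* a smooth morphism $\pi:Z\to S$, with $Z$ irreducible;
* an algebraic foliation $\mathcal F\subset T_Z$ mapping isomorphically to $\pi^*T_S$;
* a rank $r$ vector bundle $E$ on $\overline X\times_SZ$, with a flat connection $\nabla$ relative to $Z$ having logarithmic poles along $D$.

We require the monodromy representations $\rho_z$ and their characters $\chi_z$ to satisfy:

**(a)** each $\rho_z$ is semisimple, and $\chi_z$ is locally constant along the leaves;

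**(b)** on each fibre of $\pi$, the map $z\mapsto\chi_z$ has discrete fibres.

The group $\pi_1(S,\pi(z))$ acts on characters through its outer action on $\pi_1(X_{\pi(z)})$.

**Theorem A.** *For an isomonodromic family, the following are equivalent.*

1. *$\mathcal F$ is $p$-closed for almost all $p$.*
2. *The $\pi_1(S)$-orbits of the characters $\chi_z$ are finite, of size bounded independently of $z$.*
3. *Every leaf of $\mathcal F$ is algebraic.*

**Corollary B.** *Let $X\to S$ be smooth and projective with connected fibres. Let $Z\subset M_{dR}(X/S,r)$ be an irreducible closed subvariety which is a union of leaves. If the foliation on a smooth dense open subset of $Z$ is $p$-closed for almost all $p$, then $\pi_1(S,s)$ acts on $Z_s(\mathbb C)$ through a finite group, and all leaves in $Z$ are algebraic. In particular:*

* *Menzies' conjecture holds for every such family and every rank.*
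* *An arbitrary leaf is algebraic if and only if the foliation on its Zariski closure is $p$-closed for almost all $p$.*

Thus no integrality hypothesis is needed, and the $p$-curvature need vanish only on the subvariety in question. That subvariety need not be algebraic in the character variety, nor contain a point of geometric origin. The analogous linear problem, for subquotients of Gauss–Manin connections, is open [EG, §1]. Theorem A also covers invariant subvarieties of the Schlesinger and Painlevé VI systems with non-resonant exponents and irreducible monodromy.

In Theorem A, "almost all $p$" cannot be weakened to "infinitely many $p$". Take rank one connections on an elliptic curve with residue $\sqrt2$ at a moving point $s$ and residue $-\sqrt2$ at $0$. Moving $s$ around a loop multiplies holonomies by powers of $e^{2\pi i\sqrt2}$, so the orbits are infinite. When $2$ is a square modulo $p$, twisting by a power of $\mathcal O(s-0)$ trivializes the foliation. We do not settle the "infinitely many $p$" version for the whole projective moduli space considered in [LL2].

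### Method

We rescale the connections so that they degenerate to Higgs bundles (§4). Near a general Hitchin fibre of this degeneration, WKB expansion produces formal first integrals, the Voros periods (§5). The key step shows that they are independent along some boundary component (§6). Otherwise their level sets would algebraize to too many complete curves with constant monodromy. Theorems of Bost and Katz about abelian varieties then show that the flow extends to this component and has an algebraic leaf there with trivial holonomy (§7).

The periods go back to Voros [V], and the formal splitting to Sibuya; see [W]. Spectral forms obtained from generalized eigenspaces are also used in [HSZ]. The Chebotarev argument in Proposition 2.3 adapts ideas of Katz [K2] and André [A]. Related uses of closed forms and holonomy for $p$-closed foliations appear in [L1], [L2].

## 2. Abelian input

In this section all algebraic data are defined over $k=\overline{\mathbb Q}\subset\mathbb C$.

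Call a rational vector field $v$ on an irreducible variety $T$ *$p$-null* if $v^p\equiv0$ modulo almost every prime of a number field of definition. This property passes to $v$-stable subfields and finite extensions of $k(T)$. It also passes to invariant subvarieties at whose generic point $v$ is regular. Call $v\ne0$ *integrable* if it has $\dim T-1$ algebraically independent rational first integrals.

We use three published results.

**(B1)** [Bo, Theorem 2.3] Let $G$ be an algebraic group over a number field. A Lie subalgebra of $\operatorname{Lie}G$ which is closed under $p$-th powers modulo almost every prime is the Lie algebra of an algebraic subgroup.

**(B2)** [Bo, Theorem 2.9] The Grothendieck–Katz conjecture holds for solvable differential Galois groups. In particular, an iterated extension of trivial connections with almost all $p$-curvatures zero is trivial.

**(K)** [K2, Theorem 3.2] For an abelian scheme in characteristic $p$, put $\mathcal H=H^1_{dR}$. The $p$-curvature $\psi(v)$ is, up to sign, the composite
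$$\mathcal H\twoheadrightarrow \mathrm{Fr}^*\mathrm{Fil}^1\xrightarrow{\ \mathrm{Fr}^*\kappa(v)\ }\mathrm{Fr}^*(\mathcal H/\mathrm{Fil}^1)\hookrightarrow\mathcal H.$$
Here $\kappa$ is the Kodaira–Spencer map and $\mathrm{Fr}$ is absolute Frobenius of the base. All three maps are functorial.

**Lemma 2.1.** *Let $v$ be $p$-null on $T$, and let $\phi:T\dashrightarrow G$ be a map to a commutative algebraic group. The span $\mathfrak h\subset\operatorname{Lie}G$ of the values of $d\phi(v)$ is the Lie algebra of a connected algebraic subgroup $G_1$.*

*Consequently $v$ is tangent to the fibres of $T\dashrightarrow G/G_1$, and every invariant form on $G_{\mathbb C}$ whose pullback kills $v$ comes from $G/G_1$.*

*Proof.* Write $d\phi(v)=\sum f_i\xi_i$, where the $\xi_i$ form a basis of $\mathfrak h$. The $f_i$ are linearly independent over $k$, and remain independent over $\overline{\mathbb F}_p$ modulo almost every prime.

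The field $v+\sum f_i\xi_i$ is tangent to the graph of $\phi$. So is its $p$-th power, which by Jacobson's formula equals
$$\sum f_i^p\xi_i^p+\sum v^{p-1}(f_i)\xi_i.$$
This field is vertical over $T$, so it vanishes. Since the $f_i^p$ are independent, $\xi_i^p\in\mathfrak h$ modulo almost every prime. Apply (B1). ∎

**Lemma 2.2.** *Let $v$ be $p$-null on a smooth projective variety $F$, and let $\alpha$ be a holomorphic one-form on $F(\mathbb C)$. If $\alpha(v)$ is a constant $c$, then $c=0$.*

*Proof.* Apply Lemma 2.1 to $v+\partial_z$ and the map $F\times\mathbb A^1_z\to\operatorname{Alb}(F)\times\mathbb G_a$. The group $G_1$ surjects onto $\mathbb G_a$. It must therefore contain $\mathbb G_a$, since otherwise it would be an abelian variety. The form $\alpha-c\,dz$ kills $\operatorname{Lie}G_1$, so $c=0$. ∎

**Proposition 2.3.** *Let $A\to T$ be an abelian scheme over a smooth variety, $v$ a vector field on $T$, and $V\subset\mathcal H=H^1_{dR}(A/T)$ a subconnection. Suppose $\psi(v)$ kills $V$ modulo almost every prime. Then $A$ has an isogeny factor $A'$ with $V\subset H^1_{dR}(A'/T)$ and $\kappa_{A'}(v)=0$.*

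*Proof.* By [D2, §§4.2, 4.4], the local system $H^1(A_t,\mathbb Q)$ is semisimple, and the centre of its endomorphism algebra has Hodge type $(0,0)$. This centre is a product of number fields $F_i$ acting on $A$ up to isogeny. The action is defined over $k$, by rigidity of endomorphisms.

We obtain $A\sim\prod A_i$ and $H^1_{dR}(A_i/T)=\bigoplus_{\iota:F_i\to k}\mathcal H_\iota$. Since $\mathcal H$ has regular singularities, the $\mathcal H_\iota$ are its isotypic components.

Suppose $V$ projects nontrivially to $\mathcal H_\iota$. Then $\mathcal H_\iota$ is a quotient of a power of $V$, so $\psi(v)$ kills it. Define all the data over a Galois number field. For any embedding $\iota':F_i\to k$, Chebotarev's theorem gives infinitely many primes $\mathfrak p$ with $\mathrm{Frob}_{\mathfrak p}\circ\iota'=\iota$.

At such a prime, the $\iota$-part of $\mathrm{Fr}^*\kappa(v)$ is the pullback of the $\iota'$-part of $\kappa(v)$. By (K), the latter vanishes modulo infinitely many primes, so it is zero. Hence $\kappa_{A_i}(v)=0$. Let $A'$ be the product of these $A_i$. ∎

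**Proposition 2.4.** *Let $v$ be $p$-null on $T$, and let $g$ be a section of $H^1_{dR}(A/T)$ with $\nabla_vg=0$. If a rational vector field $w$ kills all rational first integrals of $v$, then $\nabla_wg=0$.*

*Proof.* We may shrink $T$ and pass to finite covers, because first integrals on a cover are algebraic over those on $T$.

We have $\psi(v)g=\nabla_v^pg-\nabla_{v^p}g=0$. The operator $\psi(v)$ commutes with the connection [K1, §5.2], so it kills the subconnection generated by $g$. By Proposition 2.3 we may assume $\kappa_A(v)=0$.

Choose a polarization and a level structure. The resulting map to a fine moduli space of abelian varieties is constant along $v$, hence along $w$. Write $g=\sum f_ie_i$ in a frame pulled back from that space. Then $\nabla_ve_i=\nabla_we_i=0$. It follows that $vf_i=0$, hence $wf_i=0$, hence $\nabla_wg=0$. ∎

**Proposition 2.5.** *Let $F\to S_1$ be smooth and projective with connected fibres, over a curve with étale coordinate $s$. Let $v$ be $p$-null on $F$, with $vs=1$. Suppose that over some disc in $S_1(\mathbb C)$ there are holomorphic relative one-forms which are killed by the Lie derivative $\mathcal L_v$ and span the relative cotangent space at some point. Then $v$ is integrable.*

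*Proof.* Let $W_0$ be the space of regular one-forms on the generic fibre. Define
$$W_{j+1}=\{\alpha\in W_j:\mathcal L_v\alpha\in W_j\}.$$
Each step takes the kernel of a $k(S_1)$-linear map. The sequence therefore stabilizes at a space $W$ whose formation commutes with extension to meromorphic functions on the disc. The given forms lie in that extension. So $W$ generically spans $\Omega^1_{F/S_1}$.

On an affine open set where $v$ is regular, $\mathcal L_v$ induces the Gauss–Manin connection. Restriction to a dense open set is injective on $H^1$ of a fibre. Thus $(W,\mathcal L_v)$ is a subconnection of $H^1_{dR}(F/S_1)$. Its $p$-curvature is $\mathcal L_v^p=\mathcal L_{v^p}=0$.

Apply Proposition 2.3 to the Albanese scheme. The resulting factor is isotrivial. After an étale base change, we obtain a map $\phi:F\to A_0$ to a fixed abelian variety and invariant forms $w_i$ whose pullbacks give a horizontal basis of $W$.

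By Cartan's formula, $f_i=(\phi^*w_i)(v)$ is constant on fibres, so $f_i\in k(S_1)$. The forms $\phi^*w_i-f_i\,ds$ generically span the annihilator of $v$. By Rosenlicht's theorem [Se, Ch. V], the $f_i\,ds$ are pullbacks of invariant forms on a generalized Jacobian $J$. Lemma 2.1, applied to $F\dashrightarrow A_0\times J$, now gives a map of rank $\dim F-1$ which is constant along $v$. ∎

**Lemma 2.6.** *Let $v$ be a regular $p$-null vector field on a smooth variety, and let $s$ be a function with $vs=1$. Let $\Lambda$ be a smooth invariant algebraic curve. If the conormal connection of $\Lambda$ is an iterated extension of trivial connections, then the holonomy of $\Lambda$ is trivial.*

*Proof.* Let $I$ be the ideal of $\Lambda$. Since $s$ is étale on $\Lambda$, each $\mathcal O/I^N$ has a unique $\mathcal O_\Lambda$-algebra structure compatible with $s$ and lifting the identity. The field $v$ makes it a connection with almost all $p$-curvatures zero. Its monodromy is the action of holonomy on jets of a transversal.

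Its graded pieces are symmetric powers of $I/I^2$, so it is trivial by (B2). Every holonomy germ thus has the Taylor series of the identity. ∎

## 3. Reduction to curves over $\overline{\mathbb Q}$

Sections 3–7 prove (1)⇒(2).

**Lemma 3.1.** *Condition (2) holds if it holds on a nonempty Euclidean open subset of $Z$. The same is true for orbits under the fundamental groups of the fibres of a morphism $S\to P$ which is a topological fibration.*

*Proof.* These groups are finitely generated. Hence the intersection $\Gamma_N$ of the subgroups of index at most $N$ is characteristic and of finite index. The locus where $\Gamma_N$ fixes $\chi_z$ is a closed analytic subset of the connected manifold $Z$. If it has interior, it is all of $Z$. ∎

We may therefore shrink $S$ and $Z$ and make dominant étale base changes. We use the Lefschetz theorem [GM] twice, the zero-dimensional cases being trivial.

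First replace $\overline X$ by a relative curve $C$ such that $\pi_1(C_s\setminus D)\to\pi_1(X_s)$ is surjective. This preserves (a), (b) and the sizes of the orbits. We may assume $D$ is a union of sections.

Next restrict to a general curve in $S$ whose fundamental group surjects onto $\pi_1(S)$, and take a component of its preimage in $Z$. The restricted foliation is still $p$-closed. The leaves through this component fill an open subset of $Z$, so it suffices to treat the restriction.

Now $S$ is a curve with an étale coordinate $s$. Let $\partial$ be the section of $\mathcal F$ with $\partial s=1$. Condition (1) says that $\partial^p\equiv0$, because $\partial^ps=0$.

Choose a rational function $x$ on $C$ which is nonconstant on the generic fibre. Extend $\partial$ to $C\times_SZ$ by $\partial x=0$. In a rational frame write $\nabla_x=\partial_x+M$. We claim that there is a rational matrix $G$ with
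$$\partial M=\partial_xG+[M,G].\tag{3.1}$$
For general $z$, consider the class of $(\partial M)\,dx$ in $H^1_{dR}(\operatorname{End}E_z)$ on an affine open part of the fibre. Under Deligne's comparison isomorphism [D1] it is, up to sign, the derivative of the monodromy along the leaf. It vanishes by (a), so (3.1) is solvable at $z$. Since $\mathbb C$ is uncountable, one bound on the poles of $G$ works for a Zariski dense set of $z$. The resulting finite linear system is then solvable generically, proving the claim.

The characteristic polynomials of the residues are constant along leaves, since the local monodromy eigenvalues are.

Spread all these data out over a $k$-variety $P_0$, so that the original family is a geometric generic fibre. On the total space, $\partial$ is $p$-null. Map this total space to $P_0\times\mathbb A^N$ using the coefficients of the characteristic polynomials of the residues, and let $P$ be the closure of the image. Change base from $P_0$ to $P$ and shrink. Reusing the earlier letters, we reach the following situation over $k$.

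**Setup.** The morphism $S\to P$ is a smooth, topologically locally trivial family of connected curves, with $S$ and $P$ smooth and affine. There are étale coordinates $\tau=(\tau_i)$ on $P$ and $(s,\tau)$ on $S$. The irreducible variety $Z$ is smooth over $S$, of relative dimension $n$. It carries a $p$-null vector field $\partial$ with $\partial s=1$ and $\partial\tau=0$. The logarithmic connection $(E,\nabla)$ on $C\times_SZ$ satisfies:

* **(H1)** There is a rational operator $\nabla_\partial=\partial+G$ commuting with $\nabla_x$. In particular, $\partial\chi_z=0$.
* **(H2)** On some nonempty Euclidean open subset of $Z$, the map $z\mapsto\chi_z$ is an immersion along the fibres of $Z\to S$.
* **(H3)** The characteristic polynomials of the residues have coefficients in $\mathcal O(P)$.

Here (H2) follows from (b) and the constant rank theorem. By Lemma 3.1 it remains to prove the following.

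**Theorem 3.2.** *For $z$ in some nonempty Euclidean open subset of $Z$, the orbits of $\chi_z$ under the fundamental groups of the fibres of $S\to P$ have bounded size.*

We continue to shrink $S$ and $Z$ when convenient.

## 4. A degeneration to Higgs bundles

### 4.1 The locus of bounded coefficients

Choose a cyclic vector $\varepsilon$ for $\nabla_x$ over the function field of $C\times_SZ$:
$$\nabla_x^r\varepsilon+c_1\nabla_x^{r-1}\varepsilon+\dots+c_r\varepsilon=0.\tag{4.1}$$
Write $c_i=Q_i/Q_0$, where the $Q_i$ are sections of a sufficiently ample line bundle on $C/S$, with coefficients in $k(Z)$. They define a rational map $[Q_0:\dots:Q_r]$ from $Z$ to a projective bundle over $S$. Each entry here is a vector in a space of sections.

Shrink $Z$ so that this map is a morphism, $Q_0\neq0$, and $\varepsilon$ is cyclic on every fibre. Choose a normal compactification $\overline Z$, projective over $S$, to which the map extends. Let $Z^+\subset\overline Z$ be the open set where the section $Q_0$ is not identically zero.

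**Lemma 4.1.** *The characters $\chi_z$ extend holomorphically to $Z^+$. There are countably many proper closed subvarieties $N_j\subset Z^+_{\mathbb C}$ such that every complete irreducible curve in a fibre of $Z^+\to S$, over any algebraically closed extension of $\mathbb C$, lies in some $N_j$.*

*Proof.* Let $z\in Z^+$. Any loop in $C_{\pi(z)}\setminus D$ can be moved off the zeros of $Q_0(z)$ and the points where $x$ is not a coordinate. Along such a loop, (4.1) has coefficients holomorphic in the parameter near $z$. The trace of its monodromy gives the extension.

Consequently $\chi_z$ is constant on complete curves in the fibres, and these curves avoid the open set in (H2). They are parametrized by countably many finite type subschemes of the Hilbert scheme. Each subscheme sweeps out a constructible set which misses a nonempty Euclidean open set, so is not Zariski dense. Take the $N_j$ to be the closures of these sets. ∎

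### 4.2 The Hitchin map

Put $\lambda=t^m$, and extend $\partial$ by $\partial t=0$. Let $\overline{\mathcal Z}$ be the normalized graph of the rational map
$$[Q_0:\lambda Q_1:\dots:\lambda^rQ_r]$$
on $\overline Z\times\mathbb A^1_t$. Choose $m$ divisible by all multiplicities of the special fibre obtained for $m=1$. By Abhyankar's lemma and normality, the fibre $t=0$ is then reduced. We may assume that all its components dominate $S$.

Let $\mathcal Z\subset\overline{\mathcal Z}$ be the open set where the first entry is nonzero. Over $t\ne0$ it equals $Z^+\times\mathbb G_m$. Its special fibre $\mathcal Z_0$ is nonempty, since it contains $Z\times\{0\}$. The first entry cuts out a divisor $\Delta\subset C\times_S\mathcal Z$ which is finite over $\mathcal Z$. The functions $\lambda^ic_i$ are regular outside $\Delta$.

Let $\mathcal A\to S$ be the vector bundle with fibres $\bigoplus_{i=1}^rH^0(C_s,\omega(D)^{\otimes i})$.

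**Lemma 4.2.** *Modulo $\lambda$, the differentials $\lambda^ic_i\,dx^i$ define a morphism $h_m:\{\lambda=0\}\to\mathcal A$ on the subscheme $\{\lambda=0\}\subset\mathcal Z$. Its reduction $h:\mathcal Z_0\to\mathcal A$ is proper. The sections of $\omega(D)^{\otimes i}$ in the image of $h$ vanish on $D$.*

*Proof.* Let $R$ be the discrete valuation ring of a component of $\mathcal Z_0$. At the generic point of the closed fibre of $C_R$, the vectors
$$\varepsilon,\ (\lambda\nabla_x)\varepsilon,\ \dots,\ (\lambda\nabla_x)^{r-1}\varepsilon\tag{4.2}$$
span a lattice stable under $\lambda\nabla_x$. Glue it to $E$ and take the reflexive extension. This gives a vector bundle $\mathcal E$ on the regular surface $C_R$.

The operator $\lambda\nabla$ maps $\mathcal E$ to $\mathcal E\otimes\omega(D)$ in codimension one, hence everywhere. Modulo $\lambda$ it is a Higgs field with characteristic coefficients $\lambda^ic_i\,dx^i$. By (H3), its residues are nilpotent modulo $t$.

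This defines $h_m$ at the generic points of $\{\lambda=0\}$. The coordinates of a section of $\omega(D)^{\otimes i}$ are linear combinations of its values at finitely many points. Étale locally near any point of $\mathcal Z_0$, these points can be chosen outside $\Delta$ and where $x$ is a coordinate. Thus $h_m$ extends to all of $\{\lambda=0\}$, a scheme with no embedded points.

For properness, take an arc in $\overline{\mathcal Z}_0$ with generic point in $\mathcal Z_0$, along which $h=(h_i)$ is regular. Normalize the first entry $Q_0$ to be regular and nonzero at the closed point. The other entries are $Q_0h_i/dx^i$, so they are regular too. Hence the closed point lies in $\mathcal Z_0$. ∎

### 4.3 A general Hitchin fibre

Choose an irreducible component of $h(\mathcal Z_0)$, and a small dense open subset of it meeting no other component. Let $B$ be a connected component of the Stein factorization of $h$ over this subset. Let $Y\subset\mathcal Z_0$ be its preimage, which is open in $\mathcal Z_0$. After shrinking we have the following.

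* The map $h:Y\to B$ is projective and flat, with connected reduced fibres $F_b$, and $h_*\mathcal O_Y=\mathcal O_B$.
* The map $B\to\mathcal A$ is unramified. There are functions $q=(q_1,\dots,q_d)$ on $\mathcal A$ such that $(s,\tau,q)$ are étale coordinates on $B$. Each $F_b$ has pure dimension $n-d$.
* The normalizations of the reduced spectral curves form a smooth projective family $\Sigma\to B$, possibly with disconnected fibres.

Let $\eta=\zeta\,dx$ be the tautological form on $\Sigma$. Let $\mu$ be the multiplicity of the eigenvalue $\zeta$, a positive integer on each component.

Remove from $C_B$ a divisor, finite étale over $B$, which contains $D$, the points where $x$ is not a coordinate, and the points where distinct eigenvalues meet. Call the complement $C^\circ$. Its preimage $\Sigma^\circ$ is finite étale over $C^\circ$. After shrinking $B$, the groups $H^1(\Sigma_b^\circ,\mathbb Z)$ form a local system $\mathbb H$. Put $H_b=\mathbb H_b\otimes\mathbb C$, which contains $H^1(\Sigma_b,\mathbb C)$.

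**Lemma 4.3.** *The form $\eta$ is holomorphic. Put $g_0=[\mu\eta]$. The Gauss–Manin derivative of $g_0$ maps $T_{B/S,b}$ isomorphically onto a subspace $L_b\subset H^0(\Sigma_b,\Omega^1)\subset H_b$.*

*Proof.* Fix a point of $S$, so that the curve $C$ is fixed. On the total space of the family $\Sigma$ over that point, regard $\eta$ as an absolute one-form. It is a holomorphic function times the pullback of a local generator of $\omega(D)$. That function vanishes over $D$, so the form is holomorphic.

Its Gauss–Manin derivative along $v\in T_{B/S,b}$ is represented by contraction of $d\eta$ with a lift of $v$. This is a holomorphic form on the fibre, equal to $v(\zeta)\,dx$ on $\Sigma_b^\circ$. If it vanishes, then all eigenvalues have zero derivative. Then $v$ maps to zero in $T_{\mathcal A}$, so $v=0$. ∎

## 5. Voros periods

Let $\widehat{\mathcal O}=\varprojlim\mathcal O^{an}_{\mathcal Z}/t^N$, regarded as a sheaf on $Y(\mathbb C)$. It has no $t$-torsion. Since $Y$ is reduced, a section of $\widehat{\mathcal O}/t^N$ which vanishes on a dense open set is zero. We also write $\mathbb H$ for its pullback to $Y$.

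**Proposition 5.1.** *Locally on $Y(\mathbb C)$ there are sections $a$ of $\mathbb H\otimes\widehat{\mathcal O}$, differing on overlaps by sections of $2\pi i\lambda\mathbb H$, such that*
$$a\equiv g_0\pmod t,\qquad \partial a=0.$$
*The second identity holds wherever some $t^j\partial$ is regular.*

*Proof.* **Splitting.** Complete $C\times_S\mathcal Z$ along $C^\circ\times_BY$. The cover $\Sigma^\circ\times_BY$ lifts uniquely to a finite étale cover $\mathfrak S$ of this completion. Outside $\Delta$, consider the free module on (4.2), pulled back to $\mathfrak S$, with its operator $\lambda\nabla_x$.

Modulo $t$, this module is the sum of the generalized $\zeta$-eigenspace and the other generalized eigenspaces. This decomposition lifts uniquely to one stable under $\lambda\nabla_x$. Indeed, let $A_{ij}$ be the blocks of the operator in an adapted local frame. The graph of a matrix $U$ is stable exactly when
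$$\lambda\partial_xU+A_{21}+A_{22}U-UA_{11}-UA_{12}U=0.$$
The off-diagonal blocks vanish modulo $t$, and $U\mapsto A_{22}U-UA_{11}$ is invertible. Successive approximation gives a unique solution $U\equiv0\pmod t$. The other summand is treated in the same way.

The same invertibility, applied to a leading coefficient, shows that there are no nonzero horizontal maps between the two summands, even after inverting $t$.

**Periods.** Fix $z\in Y$. Choose a generator $\sigma$ for the determinant of the $\zeta$-summand, on a Zariski open set meeting the fibre over $z$ in a dense subset $\Sigma'\subset\Sigma^\circ_{h(z)}$. Write $\lambda\nabla_x\sigma=\varphi\sigma$, so that $\varphi\equiv\mu\zeta\pmod t$. For $\gamma\in H_1(\Sigma',\mathbb Z)$, put
$$a(\gamma)=\oint_\gamma\varphi\,dx.$$
This is a section of $\widehat{\mathcal O}$ near $z$. Multiplying $\sigma$ by a unit $f$ adds $\lambda\oint_\gamma d\log f\in2\pi i\lambda\mathbb Z$.

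**Deleted points.** Let $\gamma$ be a small circle around a point of $\Sigma^\circ_{h(z)}\setminus\Sigma'$. Over a dense open subset of $Y$ we have the bundles $\mathcal E$ from the proof of Lemma 4.2. Applying the splitting to them extends the determinant line bundle, with its operator, across all deleted points. Near each such point, $\varphi\,dx$ is therefore a regular form plus $\lambda$ times a logarithmic derivative. Hence $a(\gamma)\in2\pi i\lambda\mathbb Z$ on a dense open subset of a neighbourhood of $z$.

It follows that $a(\gamma)$ is divisible by $\lambda$. Modulo $t$, the quotient is continuous with values in $2\pi i\mathbb Z$, hence constant near $z$. By density, the quotient itself equals that constant.

These circles generate the kernel of the surjection $H_1(\Sigma')\to H_1(\Sigma^\circ_{h(z)})$. Splitting this surjection gives a section $a$ of $\mathbb H\otimes\widehat{\mathcal O}$. It is independent of all choices modulo $2\pi i\lambda\mathbb H$.

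**Invariance.** Work in the completed local rings at the generic points of $\mathfrak S$, with $t$ inverted. By (H1), the off-diagonal blocks of $\nabla_\partial$ are horizontal linear maps between the two summands, so they vanish. Thus $\nabla_\partial\sigma=f\sigma$ for some $f$, and commutativity gives
$$\partial\varphi=\lambda\,\partial_xf.$$
To each finite order in $t$, the function $f$ is rational on the curve. Integrating gives $\partial a=0$ to that order on a dense open set, which proves the assertion. ∎

### The first multivalued term

Locally on $\mathcal Z$, lift the functions $q_i\circ h_m$ to regular functions $\tilde q_i$. These lifts are unique modulo $\lambda$.

The section $a$ is single-valued modulo $\lambda$. Since $h$ is proper with connected reduced fibres, holomorphic functions on the preimage of an open subset of $B$ come from $B$. Apply this successively to the coefficients of $t,\dots,t^{m-1}$. We obtain
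$$a=g(s,\tau,\tilde q,t)+\lambda u,\qquad g=g_0+tg_1+\dots+t^{m-1}g_{m-1}.\tag{5.1}$$
Here the $g_j$ are holomorphic sections of $\mathbb H\otimes\mathcal O_B$, written in local coordinates, and $u$ is a local section of $\mathbb H\otimes\widehat{\mathcal O}$.

Let $u_0$ be the reduction of $u$ modulo $t$. Changing the branch of $a$ adds a constant to $u_0$. Replacing $\tilde q$ by $\tilde q+\lambda f$ subtracts $\sum f_i\partial_{q_i}g_0$, which takes values in $L$. Therefore
$$\alpha_b=d(u_0|_{F_b})\bmod L_b$$
is a globally defined holomorphic one-form on $F_b$ with values in $H_b/L_b$. It varies holomorphically with $b$.

## 6. Independence of the periods

**Proposition 6.1.** *For very general $b\in B(\mathbb C)$, the form $\alpha_b$ is injective on the tangent space at some smooth point of $F_b$.*

*Proof.* Let $\mathcal N_j\subset\mathcal Z_{\mathbb C}$ be the closure of $N_j\times\mathbb G_m$, with $N_j$ as in Lemma 4.1. Its intersection with $Y$ is nowhere dense in $Y$. Choose $b$ such that no $\mathcal N_j$ contains a component of $F_b$. Restrict everything to the image of $b$ in $S$, and translate coordinates so that $q(b)=0$.

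**A rescaled neighbourhood.** Adjoin variables $\xi_1,\dots,\xi_d$ subject to
$$\tilde q_i=\lambda\xi_i,$$
and complete along $t=0$. Replacing $\tilde q$ by $\tilde q+\lambda f$ replaces $\xi$ by $\xi+f$. The charts therefore glue to a formal analytic space $\mathcal Y$, whose special fibre $\mathcal Y_0$ is an affine $\mathbb C^d$-bundle over $F_b$. In particular, $\mathcal Y_0$ is reduced of pure dimension $n$.

Since $Y\to B$ is flat and $t$ is a nonzerodivisor, the map $(s,\tau,\tilde q,t)$ is flat along $Y$. By base change, $\mathcal Y$ has no $t$-torsion. Formula (5.1) shows that on $\mathcal Y$
$$a=g(b,t)+\lambda w,\qquad w_0:=w\bmod t=u_0+\sum_i\xi_i\,\partial_{q_i}g_0(b).$$
The function $w$ is well defined modulo $2\pi i\mathbb H_b$. It gives a map to the torus $\mathbb T=H_b/2\pi i\mathbb H_b$.

The map $w_0:\mathcal Y_0\to\mathbb T$ is proper. Indeed, $F_b$ is compact, and by Lemma 4.3 the real part map $H_b\to\mathbb H_b\otimes\mathbb R$ is injective on $L_b$. So already $\operatorname{Re}w_0$ is proper.

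At smooth points, $w_0$ has rank $d+\operatorname{rank}\alpha_b$. Let $\ell$ be its maximal rank. We must show that $\ell=n$.

**A compact level set.** Suppose $\ell<n$. By Remmert's theorem, the image $I$ of $w_0$ is a closed analytic set of dimension $\ell$. Choose a smooth point $y\in\mathcal Y_0$ such that:

* $w_0$ has rank $\ell$ at $y$;
* $c=w_0(y)$ is a smooth point of $I$;
* the image of $y$ in $F_b$ lies in no $\mathcal N_j$.

Choose holomorphic functions $f_1,\dots,f_\ell$ near $c$ in $\mathbb T$ which restrict to coordinates on $I$ centred at $c$. Near $w_0^{-1}(c)$, the equations $f_i(w)=0$ define compatible analytic spaces $W_N$ over $\mathbb C[t]/t^N$. Their common underlying set is the compact fibre $w_0^{-1}(c)$. At $y$ they are smooth of relative dimension $n-\ell$.

**Algebraization.** The maps $W_N\to\overline{\mathcal Z}^{an}/t^N$ are proper. Their fibres are compact analytic subsets of affine spaces, so they are finite maps. By GAGA and Grothendieck's existence theorem [EGA, §5], they come from a scheme $W$ finite over $\overline{\mathcal Z}\times_{\mathbb A^1}\operatorname{Spec}\mathbb C[[t]]$.

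The scheme $W$ is proper over $\mathbb C[[t]]$ and its closed fibre maps into the open set $\mathcal Z$. Hence all of $W$ maps into $\mathcal Z$. Its component through $y$ has a complete generic fibre of dimension $n-\ell>0$, finite over a fibre of $Z^+_{\mathbb C((t))}\to S_{\mathbb C((t))}$.

Since $W$ is smooth at $y$, it has a section through $y$. The generic point of that section maps into no $N_j$, because $y$ maps into no $\mathcal N_j$. Yet it lies on a complete curve in the geometric generic fibre of $W$. The image of this curve contradicts Lemma 4.1. ∎

## 7. The flow at infinity

By Proposition 6.1, some irreducible component $Y_1$ of $Y$ has a nonempty Euclidean open subset on which $\alpha$ is injective on tangent spaces to the fibres of $h$.

Resolve $Y_1$, take the Stein factorization, and shrink $B$. This gives a smooth projective morphism $\widetilde Y\to B_1$ with connected fibres, where $B_1\to B$ is étale. The form $\alpha$ pulls back to a holomorphic relative form on $\widetilde Y$, injective outside a proper analytic subset. All these varieties are defined over $k$, and their $k$-points are Euclidean dense.

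Choose functions $y_1,\dots,y_{n-d}$ such that $(s,\tau,\tilde q,y,t)$ are étale coordinates on $\mathcal Z$ along a dense open subset of $Y_1$. Drop the tilde and write
$$\partial=\partial_s+\sum_i\beta_i\partial_{q_i}+\sum_j\nu_j\partial_{y_j}.$$

### Step 1. The field $\partial$ has no pole along $Y_1$

By (5.1), the equation $\partial a=0$ reads
$$\partial_sg+\sum_i\beta_i\,\partial_{q_i}g+t^m\,\partial u=0.\tag{7.1}$$
Regard this as a linear system in the unknowns $\beta_i$ and $t^m\nu_j$. Its coefficients and constant term have no pole in $t$. Modulo $t$, its coefficient vectors are $\partial_{q_i}g_0$ and $\partial_{y_j}u_0$. These are generically independent, by Lemma 4.3 and the choice of $Y_1$. Hence $\beta_i$ and $t^m\nu_j$ have no pole along $Y_1$.

Let $e$ be the pole order of $\partial$, so $0\le e\le m$. Put
$$v=(t^e\partial)|_{Y_1}\neq0.$$
Since $\partial t=0$, we have $(t^e\partial)^p=t^{ep}\partial^p$. So $v$ is $p$-null.

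The last term of (7.1) is $t^{m-e}(vu_0+O(t))$. Expand $\beta_i=\sum_l\beta_{i,l}t^l$. The function $g$ is independent of $y$, and the vectors $\partial_{q_i}g_0$ form a basis of $L$. Comparing coefficients of $t^l$ shows inductively that $\beta_{i,l}$ is independent of $y$ for $l<m-e$. The coefficient of $t^{m-e}$ then shows that
$$vu_0\bmod L\quad\text{is independent of }y.\tag{7.2}$$

Suppose $e>0$. Then $v$ is tangent to the fibres of $\widetilde Y\to B_1$. On the fibre over a general $k$-point, (7.2) says that $\alpha(v)$ is constant. By Lemma 2.2 it is zero. This contradicts the generic injectivity of $\alpha$. Hence $e=0$.

### Step 2. The flow on $B_1$ is integrable

Since $e=0<m$, the functions $\beta_{i,0}$ are independent of $y$, so they lie in $k(B_1)$. Thus $v$ induces the $p$-null field
$$\delta=\partial_s+\sum_i\beta_{i,0}\partial_{q_i}$$
on $B_1$. The constant term of (7.1) gives $\nabla_\delta g_0=0$.

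Apply Proposition 2.4 to the Jacobian of $\Sigma$ and the algebraic section $g_0$. If a rational field $w$ kills every first integral of $\delta$, then $w\tau=0$ and $\nabla_wg_0=0$. The field $w-(ws)\delta$ is vertical over $S$ and kills $g_0$, so it vanishes by Lemma 4.3. Therefore $\delta$ is integrable.

### Step 3. There is an algebraic leaf with trivial holonomy

Let $S_1\subset B_1$ be the algebraic leaf of $\delta$ through the image of a general $k$-point at which $\alpha$ is injective. Put $F=\widetilde Y\times_{B_1}S_1$.

If $w$ is vertical over $S$, then so is $[\delta,w]$, and
$$\nabla_\delta\nabla_wg_0=\nabla_{[\delta,w]}g_0.$$
So over a disc in $S_1$, the spaces $L_b$ form a constant subspace $L$ of a fixed vector space $H$. The components of $\alpha$ in a basis of $H/L$ are holomorphic relative one-forms on $F$ over this disc. They generically span the relative cotangent space, and (7.2) says that $\mathcal L_v$ kills them. By Proposition 2.5, $v|_F$ is integrable.

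Let $\Lambda$ be its leaf through a general $k$-point. After deleting finitely many points, $\Lambda$ is a smooth algebraic curve in $Y_1$, near which $\mathcal Z$ is smooth and $\partial$ is regular. The inclusions
$$\Lambda\subset F\subset Y_1\subset\mathcal Z,$$
valid near $\Lambda$, filter its conormal connection. The three graded pieces have horizontal bases given by the differentials of the first integrals of $v|_F$, the differentials of those of $\delta$, and $dt$. By Lemma 2.6, $\Lambda$ has trivial holonomy in $\mathcal Z$.

### Step 4. Proof of Theorem 3.2

The curve $\Lambda$ maps dominantly to a fibre of $S\to P$. The image $\Gamma'$ of its fundamental group therefore has finite index in the fundamental group of that fibre.

Fix $z_0\in\Lambda$ and finitely many loops generating $\pi_1(\Lambda,z_0)$. Since the holonomy is trivial, these deform to closed loops in the leaf through every point sufficiently near $z_0$. Their images in the nearby fibres of $S\to P$ generate the corresponding subgroup $\Gamma'$.

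Take such a nearby point $(z,t)$ in the dense open set $Z\times\mathbb G_m$. Its loops stay in $Z^+\times\{t\}$. By Lemma 4.1 and (H1), the character is locally constant along them. Hence $\Gamma'$ fixes $\chi_z$.

This holds on a nonempty Euclidean open set of $z$. It proves Theorem 3.2, and with it (1)⇒(2). ∎

## 8. The remaining implications

We return to the complex setting of Theorem A. These implications are standard; we include the arguments.

**(2)⇒(3).** Fix $z$, and choose a connected étale neighbourhood $S'$ of $\pi(z)$ over which $X$ has a section. Then $\pi_1(X_{S'})=\Pi\rtimes\pi_1(S')$, where $\Pi=\pi_1(X_{\pi(z)})$. After a finite étale cover, $\pi_1(S')$ fixes the isomorphism class of each irreducible constituent $\rho_i$ of $\rho_z$.

The semidirect product then acts on the algebra $\mathbb C[\Pi]/\ker\rho_i$, with $\Pi$ acting by left multiplication. As a $\Pi$-module this algebra is $\rho_i^{\oplus\dim\rho_i}$. Thus $\rho_z^{\oplus r!}$ extends to a local system on $X_{S'}$. By [D1] it comes from an algebraic flat bundle $\mathcal V$ with regular singularities.

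Consider the pairs $(z',s')\in Z\times_SS'$ such that $E_{z'}^{\oplus r!}\cong\mathcal V_{s'}$ as flat bundles on $X_{s'}$. Bounding the poles of an isomorphism shows that these pairs form a countable union of constructible sets. By (b), each of these sets has dimension at most $\dim S$. Their union contains the lifted germ of the leaf through $z$. By Baire's theorem, the leaf is algebraic.

**(3)⇒(1).** A foliation with algebraic leaves is generically the kernel of the differential of a rational map [G]. Such a kernel is closed under $p$-th powers. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** The points of $M_{dR}(X/S,r)$ represent semisimple flat bundles, and the isomonodromy connection is algebraic [Si]. Choose a semisimple representative at the geometric generic point of $Z$ and spread it out. This gives a dominant étale map $Z'\to Z$ and an isomonodromic family on $Z'$. Condition (b) holds by the Riemann–Hilbert correspondence.

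By Theorem A, orbits have size at most some $N$ on a dense open subset of $Z$. By continuity, the group $\Gamma_N$ of Lemma 3.1 fixes every point of $Z_s$. The proof of (2)⇒(3) now applies to every leaf in $Z$, using the locus where the two maps to $M_{dR}(X/S,r\cdot r!)$ agree.

Suppose the $p$-curvature vanishes on the moduli stack for almost all $p$. Then the $p$-th powers of the horizontal lifts of coordinate vector fields kill local functions on the coarse space. So each reduced irreducible component satisfies the hypothesis, which proves Menzies' conjecture.

Finally, the Zariski closure of a leaf is irreducible and invariant. If the leaf is algebraic, the foliation on its closure is the whole tangent sheaf and is $p$-closed. The converse is the first assertion of the corollary. ∎
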